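# Uniqueness of the invariant Edwards–Anderson spin glass on ℤ² at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gaussian Edwards–Anderson model on ℤ² has exactly one translation-invariant joint law of couplings and spins at each temperature $T\ge0$. At $T=0$ this law is carried by a single ground state pair determined by the couplings. At $T>0$ it is carried by at most two pure states, related by the global spin flip. Periodic systems converge without passing to a subsequence. No boundary condition, even one chosen with knowledge of the couplings, changes the even local correlations on a positive fraction of a large box.

## 1. Introduction

Let $J=(J_e)$ be independent standard Gaussians on the edges of ℤ². For $\sigma\in\{\pm1\}^{\mathbb Z^2}$ and finite $A\subset\mathbb Z^2$, put $\sigma_A=\prod_{v\in A}\sigma_v$. The Edwards–Anderson (EA) Hamiltonian is $-\sum_eJ_e\sigma_e$. Let $\partial U$ be the set of edges with exactly one endpoint in $U$. A *ground state* is a configuration satisfying $\sum_{e\in\partial U}J_e\sigma_e\ge0$ for all finite $U$.

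Fix $\beta\in(0,\infty]$. Let $\mathcal G(J)$ be the set of Gibbs measures or, if $\beta=\infty$, of probability measures on ground states. Put $\Lambda_L=[-L,L]^2\cap\mathbb Z^2$. Let $\mathcal G_L(J)\supset\mathcal G(J)$ consist of the measures that satisfy the Gibbs or ground state condition for subsets of $\Lambda_L$. These are the finite-volume states with arbitrary boundary conditions, and their mixtures.

Following Berger and Tessler [BT], an *invariant EA$_\beta$ distribution* is a translation-invariant law of $(J,\sigma)$ under which the conditional law of $\sigma$ given $J$ lies in $\mathcal G(J)$.

**Theorem.** *For every $\beta\in(0,\infty]$ there is a measurable, translation-covariant map $J\mapsto\mu_J\in\mathcal G(J)$, defined almost surely, with the following properties.*

**(a)** *$\mathbb P(dJ)\,\mu_J(d\sigma)$ is the only invariant EA$_\beta$ distribution.*

**(b)** *If $\beta=\infty$, then $\mu_J$ is uniform on one pair $\pm\sigma^*(J)$. If $\beta<\infty$, it is the average of one extremal Gibbs measure and its global flip, which may coincide.*

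**(c)** *The Gibbs measures (or ground state pairs) in $\Lambda_n$ with periodic boundary conditions converge locally to $\mu_J$, in probability, as $n\to\infty$.*

**(d)** *Almost surely, for every finite $A$ of even size,*
$$\lim_{L\to\infty}\ \sup_{\rho\in\mathcal G_L(J)}\ \frac1{|\Lambda_L|}\sum_{v\in\Lambda_L}\big|\rho(\sigma_{A+v})-\mu_J(\sigma_{A+v})\big|=0 .$$

Parts (a) and (b) answer the first open problem of [BT], in the translation-invariant setting of that paper. At $\beta=\infty$, parts (b) and (c) prove the conjecture, studied in [NS01, ADNS], that the planar periodic metastate is a single ground state pair.

Part (d) applies to all Gibbs and ground states. It says that *incongruent* states, whose edge correlations differ at positive density, do not exist, as predicted by Fisher and Huse [FH]. This excludes replica symmetry breaking and the chaotic pairs picture on ℤ². It also shows that the periodic–antiperiodic domain wall has $o(n^2)$ edges.

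The theorem does not decide whether the spin flip symmetry is broken at some $T>0$. Nor does it exclude exceptional, non-invariant states that differ from $\mu_J$ at zero density.

### Previous results

- Newman and Stein [NS01] proved that two ground states drawn independently from the planar periodic metastate differ by at most one domain wall.
- On the half-plane, Arguin, Damron, Newman and Stein [ADNS] proved that the metastate is a single pair. Arguin and Damron [AD] proved that the number of ground states there is two or infinite.
- Volume-order variance bounds for energy and free energy differences are known under additional hypotheses on the putative states [ANSW, NS24].
- Berger and Tessler [BT] proved that unsatisfied edges do not percolate in invariant distributions at low temperature.
- Newman and Stein recently excluded critical droplets with positive-density boundary, and a related instability; see [NS26]. I recall that a preprint of the first of those results announced the planar single-pair statement for metastates at $T=0$. I have not been able to check this, and [NS26], of November 2026, describes the multiplicity question as unresolved. None of that work is used here.

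### The idea

Two different states disagree along a single domain wall of positive density. Take two distant faces $x,y$ on the wall, and reverse the signs of the couplings along a fixed dual path $\gamma$ from $x$ to $y$. This preserves the law of $J$. By planarity it is gauge-equivalent to reversing them along the wall, which does not change the total energy of the two states. It therefore exchanges the two states on a macroscopic region.

With three states this is contradictory, because the first state cannot turn into each of the other two. With two states, their sum is a function of $J$ and is therefore stable under noise. A convexity inequality then makes each state stable separately, so a change on the sparse set $\gamma$ cannot have a macroscopic effect.

We borrow metastates and perturbations of size $1/L$ from Aizenman and Wehr [AW], rungs from [NS01], and two-replica cycle flips from cluster algorithms [Ho]. The positivity in Lemma 2 is the mechanism behind Hu's inequality for convex functions [Hu].

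## 2. Common tools

### Notation

For a finite edge set $S$, let $J^S$ be $J$ with signs reversed on $S$, let $J_S$ be its restriction to $S$ extended by zero, and let $\langle u\rangle_S=|S|^{-1}\sum_{e\in S}u_e$. Let $\sigma^U$ be $\sigma$ flipped on $U$. The letter $h$ denotes a finitely supported function on edges, and $h\cdot\sigma=\sum h_e\sigma_e$. Let $E_L$ be the set of edges inside $\Lambda_L$.

We identify edges with dual edges, so that an edge set is a graph on the faces. A finite edge set has all degrees even if and only if it equals $\partial U$ for a finite $U$. The *wall* between two configurations is $W=\{e:\sigma^1_e\ne\sigma^2_e\}$. All its degrees are even.

We use three standard facts about translation-invariant random structures on ℤ² (see [BK, LP]).

- **(E)** If $g_e\ge0$ is bounded and stationary, then $\langle g\rangle_{E_R}$ converges a.s. The limit is a.s. positive on the event that some $g_e>0$.
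- **(BK)** Every component of an invariant random subgraph has at most two ends.
- **(MT)** By mass transport, one cannot covariantly select a finite nonempty subset of an infinite class of a covariant partition. The objects partitioned may be faces or paths of bounded length.

Throughout, $x,y,z$ are independent uniform faces of $\Lambda_L$, independent of everything else. Let $\gamma$ be the dual path from $x$ to $y$ that moves first horizontally and then vertically. Then
$$\max_e\mathbb P(e\in\gamma)=O(1/L).\tag{1}$$
Let $Q$ be the translate of $E_R$ centred at the lower left corner of $z$. For fixed $R$, a uniform edge of $Q$ is asymptotically uniform on $E_L$ in total variation. A quantity is *negligible* if it tends to zero in probability when first $L\to\infty$ and then $R\to\infty$.

### Chains

A *bridge* of $W$ is an edge on no finite cycle of $W$. The *blobs* are the components left after deleting the bridges. By parity, both sides of a bridge are infinite. Call $W$ a *chain* if it has exactly one infinite component $W_\infty$, all blobs are finite, and contracting the blobs of $W_\infty$ gives a bi-infinite path.

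Let $\mathsf C$ be the event that $W$ is a chain and $x,y\in W_\infty$. Let $\mathsf{All}$ and $\mathsf{None}$ be the subevents of $\mathsf C$ on which, respectively, all or none of the bridges in $Q$ separate $x$ from $y$ in $W$.

**Lemma 1.** *Let $W$ be an invariant random wall and fix $R$. Then $\mathbb P(\mathsf C\setminus(\mathsf{All}\cup\mathsf{None}))\to0$ as $L\to\infty$.*

*Let $G$ be a jointly invariant set of faces of $W_\infty$, empty unless $W$ is a chain, that contains a given face with probability $p>0$. Then*
$$\liminf_L\mathbb P(\mathsf{All},\ x,y\in G)\ge p^3/3 .$$
*Moreover, for an independent uniform $e\in E_L$,*
$$\liminf_L\mathbb P(x,y\in G,\ e\text{ is a bridge separating }x\text{ from }y)>0 .$$

*Proof.* Let $H$ be the smallest interval of blobs containing the endpoints of all bridges in $Q$, and also containing $z$ if $z\in W_\infty$. It is finite and the law of its size does not depend on $L$. So it misses $x$ and $y$ with probability $1-o(1)$. When it does, $\mathsf C$ implies $\mathsf{All}$ or $\mathsf{None}$, and it implies $\mathsf{All}$ if the blob of $z$ lies between those of $x$ and $y$.

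By Jensen's inequality, $\mathbb P(x,y,z\in G)\ge p^3$. The probability that two of these faces share a finite blob tends to zero. By exchangeability, each of the three is equally likely to be in the middle. This proves the first bound. The second follows by taking $e$ uniform in $Q$, with $R$ large, and applying (E) to the bridges. ∎

### Resampling and stability

Let $\mathcal F$ be the set of convex functions $F(h)$ with $F(0)=0$ that are 1-Lipschitz for the $\ell^1$ norm. It is compact and metrizable under pointwise convergence. Define the *tilt*
$$(\theta_hF)(h')=F(h+h')-F(h).$$
Tilts act on tuples coordinatewise. For a random object $\Xi$ on which tilts act, consider the following property.

> **(R)** For every finite edge set $S$, the vector $J_S$ is independent of $(J_{S^c},\theta_{-J_S}\Xi)$.

Equivalently, the conditional law of $\theta_{-J_S}\Xi$ given $J$ depends only on $J_{S^c}$. Hence (R) is preserved when objects are joined conditionally independently given $J$. If $J'$ is obtained from $J$ by reversing signs, or by resampling, on a fixed finite set, then (R) gives
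$$(J',\theta_{J'-J}\Xi)\overset{d}{=}(J,\Xi).\tag{2}$$
Convex functions are differentiable almost everywhere. So if $F\in\mathcal F$ satisfies (R), the vector $\nabla F(0)$ of partial derivatives exists a.s.

**Lemma 2 (stability).** *Suppose $(F^1,F^2)\in\mathcal F^2$ satisfies (R), and $\nabla F^1(0)+\nabla F^2(0)=w(J)$ for a translation-covariant function $w$. Let $S\subset E_L$ be an independent random set with $\max_e\mathbb P(e\in S)\le t$. Obtain $J'$ by reversing signs, or by resampling, on $S$. Then*
$$\mathbb E\big\langle|\nabla F^1(J'-J)-\nabla F^1(0)|^2\big\rangle_{E_L}\le\varepsilon(t),$$
*where $\varepsilon(t)$ does not depend on $L$ and tends to $0$ with $t$.*

*Proof.* Condition on the couplings outside $E_L$ and on $f_i=\theta_{-J_{E_L}}F^i$, $i=1,2$. Restrict the $f_i$ to $\mathbb R^{E_L}$, where $J_{E_L}$ is still standard Gaussian. Put $u=\nabla f_1$ and $v=\nabla f_2$. In terms of Hermite coefficients, define
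$$B_t(u,v)=\sum_{e\in E_L}\sum_n(1-e^{-t|n|})\,\hat u_e(n)\,\hat v_e(n).$$
If $T_s$ is the Ornstein–Uhlenbeck semigroup, then
$$B_t(u,v)=\int_0^t\mathbb E\operatorname{tr}\big[(\nabla T_{s/2}u)(\nabla T_{s/2}v)^{\mathsf T}\big]\,ds .$$
The semigroup preserves convexity, so $\nabla T_su=e^s\operatorname{Hess}T_sf_1$ is positive semidefinite. The same holds for $v$. Thus $B_t(u,v)\ge0$, and
$$B_t(u,u)\le B_t(u+v,u+v).$$

The set $S$ meets the support of a multi-index $n$ with probability at most $\min(1,t|n|)\le2(1-e^{-t|n|})$. Therefore
$$\sum_{e\in E_L}\mathbb E|u_e(J')-u_e(J)|^2\le8B_t(u,u)\le8B_t(w,w).$$
Now remove the conditioning and expand $w_e$ in all the couplings. The mean of the right side is at most $8\sum_{e\in E_L}\sum_n(1-e^{-t|n|})\hat w_e(n)^2$. The inner sum depends only on the direction of $e$, and it tends to zero by dominated convergence. ∎

## 3. Positive temperature

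In this section $\beta<\infty$.

### Metastates

Let $\Gamma$ be a Gibbs measure for $k$ non-interacting replicas $\sigma^1,\dots,\sigma^k$ with the same couplings. It need not be a product measure. Let $\theta_h\Gamma$ be the probability measure proportional to $\exp(\beta\sum_ih\cdot\sigma^i)\,\Gamma$. A *$k$-metastate* is a translation-invariant law of such a pair $(J,\Gamma)$ that satisfies (R). Conditionally independent products of metastates are metastates.

To construct one, take the $k$-replica Gibbs measure on the torus with vertex set $\Lambda_n$, and pass to a subsequential limit in law jointly with $J$. One may add a fixed, $J$-independent, translation-invariant, finite-range interaction multiplied by $\lambda_n\to0$. Translation invariance, the Gibbs equations and (R) pass to the limit, because tilting is continuous.

Given $(J,\Gamma)$, we sample the replicas from $\Gamma$. Let $\alpha(J,\sigma)$ be the limit of the Gibbs measures in $\Lambda_n$ with boundary condition $\sigma$. By the extremal decomposition [G, Chapter 7], the measures $\alpha_i=\alpha(J,\sigma^i)$ exist a.s., and they and their product are extremal. Given $(J,\Gamma,\alpha_1,\dots,\alpha_k)$, the replicas have law $\bigotimes_i\alpha_i$. Finite changes of $\sigma$ do not affect $\alpha(J,\sigma)$, and
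$$\alpha(J+h,\sigma)=\theta_h\,\alpha(J,\sigma).$$

Put $m^i_e=\alpha_i(\sigma_e)$, and let $\bar\alpha_i$ be the average of $\alpha_i$ and its global flip. Covariances decay in extremal measures. So for any coefficients $\varphi_e\in[-1,1]$ determined by $x,y,z,J$ and the $\alpha_j$,
$$\mathbb E\langle\varphi(\sigma^i-m^i)\rangle_Q^2\le\frac1{|E_R|^2}\sum_{e,f\in E_R}\mathbb E\,|\mathrm{Cov}_{\alpha_i}(\sigma_e,\sigma_f)|\xrightarrow[R\to\infty]{}0 .\tag{3}$$

We use two more elementary facts.

*Finite energy.* Suppose a map changes only spins in a finite set $V$. Then the image of any event $\mathcal B$ has $\Gamma$-measure at least
$$2^{-k|V|}\exp\Big(-2k\beta\sum_{e\cap V\ne\emptyset}|J_e|\Big)\,\Gamma(\mathcal B).$$

*Cycle flips.* Flip both $\sigma^1$ and $\sigma^2$ inside a cycle of their wall $W$, chosen as a function of $W$. This preserves $W$ and the total energy, hence $\alpha_1\otimes\alpha_2$. It reverses $\sigma^1_e$ exactly on the cycle.

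### The wall is a chain

Let $V$ be a square with at least six sites per side. A *port* is a face incident to an edge of $W$ that has an endpoint in $V$.

**Lemma 3 (surgery).** *Given at most three ports and one face inside $V$, one can change $\sigma^2$ on $V$ so that these faces are all connected in the new wall.*

*Proof.* Write $V=\{0,\dots,n\}^2$. The wall is determined by the spins $\tau_v=\sigma^1_v\sigma^2_v$, which we may choose freely on $V$.

If a port touches $V$ only at a corner, keep the value of $\tau$ at that corner. The port's wall edge then survives, and we replace the port by the other face of that edge, which borders a side of $V$. At most three corner values are prescribed in this way.

Set $\tau_{(i,j)}=a_ib_j$, choosing $a_0,a_n,b_0,b_n$ to match the prescribed corners. Let each of the sequences $a,b$ alternate except at no more than one step, which can be placed anywhere. The new wall contains all dual rows and columns crossing $V$, apart from at most one of each. Since $n\ge5$, the exceptions can avoid the four marked faces. ∎

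**Lemma 4.** *In a metastate, almost surely, $\bar\alpha_1\ne\bar\alpha_2$ implies that $m^1\ne m^2$ and that $W$ is a chain. Almost surely, being a chain is unaffected by finite changes of spins.*

*Proof.* We first show that a wall with a bridge is a.s. a chain. Contract the blobs in the component of the bridge. Each edge of the resulting tree separates two infinite parts of $W$, so by (BK) its degrees are at most two. An infinite blob would then contain one or two distinguished bridge endpoints, contrary to (MT). So the blobs are finite and the tree is a bi-infinite path.

Suppose there is another infinite component. Take a ray in it, and a ray to each end of the first component. Choose a square $V$ such that each ray uses an edge meeting $V$, and take as ports the faces just after the last such edges. Lemma 3 produces a component with three ends. By finite energy this contradicts (BK).

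After a finite change of a chain, all sufficiently distant bridges are still bridges. Finite flips preserve null sets, so the new wall is a.s. a chain. This proves the last assertion. It also shows that being a chain has probability zero or one under the extremal measure $\alpha_1\otimes\alpha_2$. Cycle flips give
$$m^1_e-m^2_e=2\,(\alpha_1\otimes\alpha_2)\big(\sigma^1_e\mathbf 1\{e\text{ is a bridge}\}\big).$$
Hence $m^1\ne m^2$ implies that $W$ is a.s. a chain.

Finally, fix a finite edge set $S$. Condition on $J_{S^c}$, on $\theta_{-J_S}\Gamma$ and on the replicas. By (R), $J_S$ still has a density. The measures $\alpha_i^0=\alpha(J-J_S,\sigma^i)$ are now fixed, and
$$g(h)=\log\alpha^0_1(e^{\beta h\cdot\sigma})-\log\alpha^0_2(e^{\beta h\cdot\sigma})$$
is real analytic on $\mathbb R^S$. If $m^1=m^2$, then $\nabla g(J_S)=0$. This has probability zero unless $g\equiv0$, in which case $(\sigma_e)_{e\in S}$ has the same law under $\alpha_1$ and $\alpha_2$. As $S$ is arbitrary, $m^1=m^2$ a.s. implies $\bar\alpha_1=\bar\alpha_2$. ∎

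### Reversing couplings on a path exchanges the states

Consider a $2k$-metastate. Let $W^j$ be the wall between replicas $2j-1$ and $2j$. Let $\mathsf C^*$ be the event that every $W^j$ is a chain with $x,y\in W^j_\infty$. The events $\mathsf{All}$ and $\mathsf{None}$ refer to $W=W^1$. Put
$$\tilde m_e=(\theta_{J^\gamma-J}\,\alpha_1)(\sigma_e).$$

**Proposition 5.** *Both $\mathbf 1_{\mathsf C^*\cap\mathsf{All}}\langle|\tilde m-m^2|\rangle_Q$ and $\mathbf 1_{\mathsf C^*\cap\mathsf{None}}\langle|\tilde m-m^1|\rangle_Q$ are negligible.*

*Proof.* **Step 1: the exchange.** Fix $x,y$. On $\mathsf C^*$, choose a simple path $P_j\subset W^j$ from $x$ to $y$ as a function of $W^j$. Write $P_j\triangle\gamma=\partial U_j$. Flip $U_j$ in replicas $2j-1$ and $2j$, and call the resulting tuple $\eta$. The walls are unchanged, so $\sigma\mapsto\eta$ is an involution of $\mathsf C^*$.

For $i\in\{2j-1,2j\}$, the product $J^\gamma_e\eta^i_e$ equals $-J_e\sigma^i_e$ on $P_j$ and $J_e\sigma^i_e$ elsewhere. The two replicas cancel on $P_j$. Hence
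$$\sum_iJ^\gamma_e\eta^i_e=\sum_iJ_e\sigma^i_e\qquad\text{for every }e .$$
Apply the Gibbs equations on each of the countably many events where the $U_j$ are constant. They show that $\sigma\mapsto\eta$ sends $\Gamma(\cdot\mid\mathsf C^*)$ to $\Gamma'(\cdot\mid\mathsf C^*)$, where $\Gamma'=\theta_{J^\gamma-J}\Gamma$.

By (2), $(J^\gamma,\Gamma')$ has the law of $(J,\Gamma)$. So for every event $\mathcal B$ and every $\delta>0$,
$$\begin{aligned}\mathbb P\big(\mathsf C^*,\ (J^\gamma,\Gamma',\eta)\in\mathcal B\big)&\le\mathbb E\big[\mathbf 1_{\Gamma(\mathsf C^*)>0}\,\Gamma(\mathcal B\mid\mathsf C^*)\big]\\&\le\delta^{-1}\mathbb P(\mathcal B)+\mathbb P\big(0<\Gamma(\mathsf C^*)<\delta\big).\end{aligned}\tag{4}$$

**Step 2: the last term is small.** We claim that
$$\lim_{\delta\to0}\ \limsup_{|x-y|\to\infty}\mathbb P\big(0<\Gamma(\mathsf C^*)<\delta\big)=0 .\tag{5}$$
Let $\mathcal D$ be the event that all the $W^j$ are chains. Let $V_x,V_y$ be squares of side $r$ around $x,y$. Let $\mathcal D_r\subset\mathcal D$ be the event that every $W^j_\infty$ has an edge meeting $V_x$ and an edge meeting $V_y$. By stationarity, $\mathbb P(\mathcal D\setminus\mathcal D_r)\to0$ as $r\to\infty$, uniformly in $x,y$. Also
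$$\mathbb P\big(\Gamma(\mathcal D)>0,\ \Gamma(\mathcal D_r)<s\big)\le\mathbb P\big(0<\Gamma(\mathcal D)<2s\big)+s^{-1}\mathbb P(\mathcal D\setminus\mathcal D_r).$$
This is small if we choose first $s$ and then $r$.

Suppose $\mathcal D_r$ holds and $|x-y|$ is large. In each $W^j_\infty$ there is a path from a port of $V_x$ to a port of $V_y$, and a ray from a port of one of the squares, neither of which uses an edge meeting the squares. Lemma 3, applied in both squares, then produces $\mathsf C^*$. Finite energy gives $\Gamma(\mathsf C^*)\ge\kappa\,\Gamma(\mathcal D_r)$, where $\kappa>0$ has a law that does not depend on $x,y$. This proves (5).

**Step 3: block averages.** Fix $i\in\{1,2\}$ and put $\varphi=\operatorname{sign}(\tilde m-m^i)$. By (3),
$$\langle\varphi(\sigma^i-m^i)\rangle_Q\ \text{ is negligible.}\tag{6}$$
The extremal measures attached to $(J^\gamma,\eta)$ are the $\theta_{J^\gamma-J}\alpha_j$. Tilting is invertible, so $\varphi$ is also a function of these measures, $J^\gamma$ and $x,y$. Thus (3), (4) and (5) imply that
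$$\mathbf 1_{\mathsf C^*}\langle\varphi(\eta^1-\tilde m)\rangle_Q\ \text{ is negligible.}\tag{7}$$

With probability $1-o(1)$ the block $Q$ misses $\gamma$. In that case, for $e\in Q$,
$$\eta^1_e-\sigma^1_e=-2\sigma^1_e\mathbf 1_{e\in P_1},\qquad\eta^1_e-\sigma^2_e=2\sigma^1_e\mathbf 1_{e\in W\setminus P_1}.$$
On $\mathsf{None}$ the first difference is supported on non-bridge edges of $W$. On $\mathsf{All}$ the second one is.

Condition on $x,y,z,J$, the $\alpha_j$ and the walls. By cycle flips, $\sigma^1_e\sigma^1_f$ has mean zero whenever $e,f$ are non-bridge edges of $W$ in different blobs. The expected fraction of pairs in $Q$ that share a finite blob tends to zero as $R\to\infty$. Hence $\langle\varphi(\eta^1-\sigma^i)\rangle_Q$ is negligible on $\mathsf C^*\cap\mathsf{None}$ for $i=1$, and on $\mathsf C^*\cap\mathsf{All}$ for $i=2$. Combine this with (6) and (7). ∎

### Metastates are trivial

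**Proposition 6.** *In every 1-metastate, $\bar\alpha_1$ is a function of $J$.*

*Proof.* **There are at most two values.** Take three conditionally independent copies of the metastate. Suppose that $\bar\alpha_1,\bar\alpha_2,\bar\alpha_3$ are pairwise distinct with positive probability.

On this event, let $G$ be the set of faces common to the infinite components of the walls of the pairs $(1,2)$ and $(1,3)$. Apply surgery to $\sigma^2$ and to $\sigma^3$. This leaves the $\alpha_i$ unchanged, and shows that $G$ contains a given face with positive probability.

By Lemma 1, with probability bounded below independently of $R$, we have $x,y\in G$ and $\mathsf{All}$ holds for the pair $(1,2)$. On this event, Proposition 5 for the pair $(1,2)$ says that $\tilde m$ is close to $m^2$ on $Q$. Lemma 1 and Proposition 5 for the pair $(1,3)$ say that it is close to $m^1$ or to $m^3$. So
$$\min\big(\langle|m^2-m^1|\rangle_Q,\ \langle|m^2-m^3|\rangle_Q\big)$$
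is negligible on this event. This contradicts Lemma 4 and (E).

The conditional law of $\bar\alpha_1$ given $J$ is therefore carried by at most two points. Their number is a.s. constant, by ergodicity of $J$.

**There are not two values.** Suppose there are two, and list them in uniformly random order as $\mu^1,\mu^2$.

This pair satisfies (R). Indeed, $\theta_{-J_S}\bar\alpha_1$ is a function of $(J_{S^c},\sigma^1)$. The conditional law of $\sigma^1$ given $J$ has the same null sets as $\mathbb E[\theta_{-J_S}\Gamma\mid J]$, which depends only on $J_{S^c}$. So the set $\{\theta_{-J_S}\mu^1,\theta_{-J_S}\mu^2\}$ depends only on $J_{S^c}$.

Thus $\mu^1\otimes\mu^2$ is a 2-metastate in which $m^1+m^2$ is a covariant function of $J$. Apply Lemma 2 and (1) to $F^i(h)=\beta^{-1}\log\mu^i(e^{\beta h\cdot\sigma})$. They show that $\langle|\tilde m-m^1|\rangle_Q$ is negligible. By Proposition 5, $\langle|m^1-m^2|\rangle_Q$ is then negligible on $\mathsf{All}$. This contradicts Lemmas 1 and 4 and (E). ∎

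Apply Proposition 6 to a subsequential torus limit. There $\Gamma$ is flip-invariant, so $\Gamma=\bar\alpha_1$. Call this function of $J$ the state $\mu_J$. It satisfies (R) and part (b) of the theorem.

**Proposition 7.** *In every 2-metastate, $\bar\alpha_1=\bar\alpha_2=\mu_J$ almost surely.*

*Proof.* Suppose not. If, with positive probability, exactly one of the two differs from $\mu_J$, relabel so that it is the second. Otherwise both differ with positive probability. In that case, adjoin two independent replicas from $\mu_J$ and pair each with one of the original replicas.

Either way we obtain a metastate and an invariant event of positive probability on which $\bar\alpha_1=\mu_J$ and $\bar\alpha_{2j-1}\ne\bar\alpha_{2j}$ for every $j$. On this event put $G=\bigcap_jW^j_\infty$. By surgery, $G$ contains a given face with positive probability.

Apply Lemma 2 with both functions equal to $\beta^{-1}\log\mu_J(e^{\beta h\cdot\sigma})$. It shows that $\langle|\tilde m-m^1|\rangle_Q$ is negligible on our event. Proposition 5 then makes $\langle|m^1-m^2|\rangle_Q$ negligible on $\mathsf{All}\cap\{x,y\in G\}$. This contradicts Lemmas 1 and 4 and (E). ∎

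### Proof of (d) for $\beta<\infty$

Fix an even set $A$ and put $q=\mathbb E\,\mu_J(\sigma_A)^2$. Multiply the Boltzmann weight of two replicas by $\exp(\lambda\sum_v\sigma^1_{A+v}\sigma^2_{A+v})$. Let $p(\lambda)$ be the limiting log partition function per site. By the usual decomposition into blocks, this limit exists a.s. and in mean, uniformly in the boundary condition. It is deterministic and convex in $\lambda$.

Choose differentiability points $\lambda_j\downarrow0$ of $p$. At each $\lambda_j$, the mean of $\sigma^1_A\sigma^2_A$ on large tori converges to $p'(\lambda_j)$, by convexity. A diagonal subsequence gives a 2-metastate with $\mathbb E[\sigma^1_A\sigma^2_A]=p'(0+)$. Proposition 7 shows that $p'(0+)=q$. In the same way, $p'(0-)=q$.

For $\rho,\rho'\in\mathcal G_L(J)$, Jensen's inequality, applied conditionally on the spins outside $\Lambda_L$, gives
$$\frac{\lambda}{|\Lambda_L|}\sum_{v\in\Lambda_L}\rho(\sigma_{A+v})\,\rho'(\sigma_{A+v})\le p(\lambda)-p(0)+o(1),$$
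uniformly in $\rho,\rho'$. Let $L\to\infty$, and then let rational $\lambda$ tend to zero from both sides. The average of $\rho(\sigma_{A+v})\rho'(\sigma_{A+v})$ therefore tends to $q$, uniformly and a.s.

Apply this to $(\rho,\rho)$, $(\rho,\mu_J)$ and $(\mu_J,\mu_J)$. The average of $(\rho(\sigma_{A+v})-\mu_J(\sigma_{A+v}))^2$ tends to $q-2q+q=0$. ∎

## 4. Zero temperature

In this section, configurations are taken modulo the global flip and identified with their edge variables. On the torus, let $\sigma_n$ be the ground state and put
$$F_n(h)=\max_\sigma\,(J+h)\cdot\sigma-\max_\sigma\,J\cdot\sigma .$$
Let $(J,F,\sigma)$ be a subsequential limit in law. It is translation-invariant, $\sigma$ is a ground state, and $F\in\mathcal F$ satisfies (R). The relations
$$F(h)\ge h\cdot\sigma,\qquad F\big((J+h)^{\partial U}-J\big)=F(h)$$
also pass to the limit. The first gives $\sigma=\nabla F(0)$ a.s. Together they show that, whenever $P\triangle\gamma=\partial U$,
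$$F(J^\gamma-J+h)\ \ge\ -2\sum_{e\in P}J_e\sigma_e+h\cdot\sigma^U .\tag{8}$$

We will consider translation-invariant couplings $(J,F^1,F^2,\dots)$ of copies of $(J,F)$ that jointly satisfy (R). Put $\sigma^i=\nabla F^i(0)$, and let $W$ be the wall between $\sigma^1$ and $\sigma^2$. Let $\mathcal H_e$ be the σ-field generated by $\sigma^1,\sigma^2$ and $(J_f)_{f\ne e}$. Then
$$\text{the conditional law of }J_e\text{ given }\mathcal H_e\text{ has no atoms.}\tag{9}$$
To see this, fix the data that (R) makes independent of $J_e$, and vary $J_e$. If $\sigma^i_e$ is the same at two values of $J_e$, then $F^i$ is affine between them. The gradient at one is then a subgradient at the other, so the two gradients agree. Hence, off a null set of values, $(\sigma^1,\sigma^2)$ takes at most four values. Conditioning on it leaves $J_e$ with a density.

The next lemma is essentially the theorem of [NS01]. We give a short proof that covers our couplings.

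**Lemma 8.** *Almost surely, $W$ is empty or is a single bi-infinite path.*

*Proof.* On a cycle of $W$, the two ground state inequalities would force $\sum J_e\sigma^1_e=0$, which has probability zero. By parity and (BK), $W$ is therefore a disjoint union of bi-infinite paths.

Suppose there are at least two with positive probability. A *rung* is a simple dual path that joins two of them, has no other face on $W$, and has both length and $\sum|J_e|$ at most $M$. Fix $M$ so that rungs exist with positive probability. Group the rungs into classes according to the pair of paths they join.

All classes are infinite. Indeed, choose one rung starting in $\Lambda_L$ from each class that has one. Each rung meets boundedly many others, so a fixed fraction of the chosen rungs are pairwise disjoint. They touch $O(L)$ paths. Contracting those paths gives a simple planar graph, so only $O(L)$ classes occur. Thus $\sum_r1/|\text{class of }r|=O(L)$, where $r$ ranges over rungs starting in $\Lambda_L$. By stationarity the mean of this sum is proportional to the area, so it vanishes.

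Fix a class and orient its two paths in parallel. By (MT), its rungs are unbounded in both directions. Let $Y(r)$ be the total of the signed partial sums of $J_e\sigma^1_e$ along the two paths, from fixed base points to the endpoints of $r$.

By planarity, disjoint rungs $r,r'$ occur in the same order on both paths. With the segments between them, they form a cycle. The two ground state inequalities on this cycle give $|Y(r)-Y(r')|\le2M$. So $Y$ is bounded, and
$$\Delta=\limsup_{r\to+\infty}Y(r)-\limsup_{r\to-\infty}Y(r)$$
is finite and independent of the base points.

If $\Delta>0$, the rungs where $Y$ exceeds the midpoint of the two limits have a finite nonempty set of first elements. This contradicts (MT). The case $\Delta<0$ is symmetric, so $\Delta=0$ a.s. But for any edge $e$ on either path, $\Delta$ is $J_e\sigma^1_e$ plus an $\mathcal H_e$-measurable quantity. There are only countably many choices of an oriented edge and a rung naming the class, so this contradicts (9). ∎

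On $\mathsf C$, let $P$ be the segment of $W$ from $x$ to $y$. Off $\mathsf C$, put $P=\emptyset$. Define
$$X=\sum_{e\in P}J_e\sigma^1_e,\qquad D_i=F^i(J^\gamma-J).$$
By (8),
$$D_1\ge-2X\quad\text{and}\quad D_2\ge2X\qquad\text{on }\mathsf C.\tag{10}$$
Call $Z=Z_{x,y}$ *tight on* $\mathcal A$ if $\sup_{x,y}\mathbb P(\mathcal A,|Z|>M)\to0$ as $M\to\infty$.

**Lemma 9.** *$D_1+D_2$ is tight on $\{F^1\ne F^2\}$.*

*Proof.* The map (2) with $J'=J^\gamma$ preserves this event and reverses the sign of each $D_i$. It therefore suffices to control the lower tail.

Suppose first that $\sigma^1\ne\sigma^2$. Join $x$ and $y$ to $W$ by shortest dual paths, chosen covariantly, and let $\ell(x),\ell(y)$ be the sums of $|J_e|$ along them. Apply (8) to the symmetric difference of these paths and the segment of $W$ between their ends. Wall edges cancel between the two replicas, so
$$D_1+D_2\ge-4(\ell(x)+\ell(y)).$$
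The law of $\ell(x)$ does not depend on $x$. This controls the lower tail on $\{\sigma^1\ne\sigma^2\}$.

In general, resample the couplings in $E_r$ to get $J'$, and tilt the $F^i$ accordingly. Let $\pi_r$ be the conditional probability that the two new ground states differ. Convex functions that vanish at zero and have a.e. equal gradients coincide. So on $\{F^1\ne F^2\}$ we have $\pi_r>0$ for all large $r$. Resampling changes $D_1+D_2$ by at most $4\|J'-J\|_1$. By (2),
$$\begin{aligned}\delta\,\mathbb P(\pi_r>\delta,\ D_1+D_2<-2M)\le{}&\mathbb P(\sigma^1\ne\sigma^2,\ D_1+D_2<-M)\\&+\mathbb P(4\|J'-J\|_1>M).\end{aligned}$$
Let $M\to\infty$, then $\delta\to0$, then $r\to\infty$. ∎

**Proposition 10.** *Given $J$, the function $F$ takes at most two values.*

*Proof.* Take three conditionally independent copies. Suppose the event $\mathcal A$ that they are pairwise distinct has positive probability. On $\mathcal A$ all three sums $D_i+D_j$ are tight, so each $D_i$ is tight. By (10), $X$ is tight on $\mathcal A$.

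Resampling preserves $\mathcal A$, so the preceding proof also shows that $\mathbb P(\mathcal A,\sigma^1\ne\sigma^2)>0$. Let $e$ be uniform in $Q$. By Lemma 1,
$$\liminf_L\mathbb P(\mathcal A,\ e\in P)\ge c>0,\tag{11}$$
with $c$ independent of $R$.

Define the stationary field
$$\xi_f=\mathbf 1_{f\in W}\,\sigma^1_f\,\big(J_f-\mathbb E[J_f\mid\mathcal H_f]\big).$$
An invariant event of $(J,\sigma^1,\sigma^2)$ can be approximated by local events far from $f$, so it lies in $\mathcal H_f$ up to a null set. The ergodic theorem therefore gives $\langle\xi\rangle_{E_R}\to0$ in $L^2$.

By Lemma 1, $\langle\mathbf 1_P\xi\rangle_Q$ equals either $\langle\xi\rangle_Q$ or $0$ with probability $1-o(1)$. Hence
$$I=\mathbb E\big[\mathbf 1_{e\in P}\,\xi_e\tanh X\big]$$
tends to zero as $L\to\infty$ and then $R\to\infty$.

On the other hand, let $J'_e$ be a conditionally independent copy of $J_e$ given $\mathcal H_e$, and put $\zeta=\sigma^1_e(J_e-J'_e)$. The path $P$ is determined by $\mathcal H_e$ and $x,y$. Exchanging $J_e$ with $J'_e$ gives
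$$I=\tfrac12\,\mathbb E\big[\mathbf 1_{e\in P}\,\zeta\,\big(\tanh X-\tanh(X-\zeta)\big)\big].$$
The integrand is nonnegative. It is at least a positive constant $c(M,\delta)$ when $e\in P$, $|X|\le M$ and $|\zeta|\ge\delta$. By (9), (11) and tightness, we can choose $M$ and $\delta$, independently of $R$, so that this event has probability at least $c/2$ for large $L$. This contradicts $I\to0$. ∎

**Proposition 11.** *$F$ is a function of $J$.*

*Proof.* Otherwise, by ergodicity, $F$ a.s. takes exactly two values given $J$. List them in uniformly random order as $F^1,F^2$. This pair satisfies (R), because the set of conditional atoms of $\theta_{-J_S}F$ depends only on $J_{S^c}$. Each $(J,F^i)$ has a law absolutely continuous with respect to that of $(J,F)$. So (8)–(10) and Lemmas 8 and 9 apply, since they use only invariance, (R) and almost sure properties of $F$. Lemma 2 also applies, since $\sigma^1+\sigma^2$ is a covariant function of $J$.

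**A macroscopic excitation of bounded energy.** On $\mathsf C$, write $P\triangle\gamma=\partial U$. Put $\eta=(\sigma^1)^U$ and $\tilde F=\theta_{J^\gamma-J}F^1$. By (8) and (10),
$$\tilde F(h)\ge h\cdot\eta-(D_1+D_2)\qquad\text{for all }h .$$
As before, $W$ is nonempty with positive probability. By Lemma 1, with probability bounded below, $\eta$ differs from $\sigma^1$ on a fixed positive fraction of $E_L$. By Lemma 2 and (1), $\nabla\tilde F(0)$ differs from $\sigma^1$ on a fraction of $E_L$ that tends to zero in probability.

Now $D_1+D_2$ is tight, and $\tilde F$ has the law of $F^1$. So there are $c,M>0$ such that, for all large $L$, the following event has probability at least $c$:

> There is $\eta\in\{\pm1\}^{E_L}$ that differs from $\sigma^1$ on at least $c|E_L|$ edges and satisfies $F^1(h)\ge h\cdot\eta-M$ for all $h\in\mathbb R^{E_L}$.

On this event, choose $\eta$ as a function of $F^1$.

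**Such an excitation contradicts stability.** Let $J'$ be an independent copy of $J$, and put $g_e=J'_e-J_e$. Call $e$ *good* if
$$g_e\sigma^1_e\le-\delta\qquad\text{and}\qquad\partial_eF^1(g_e\mathbf 1_e)=\sigma^1_e .$$
Let $p_e$ be the conditional probability of this given $(J,F^1)$. Along the $e$-axis, $F^1$ is convex with slopes $\pm1$ and is differentiable at zero. It is therefore affine near zero. So we can fix $\delta>0$ with $\mathbb P(p_e<\delta)\le c^2/4$ for all $e$. By Markov's inequality, with probability at least $c/2$, the vector $\eta$ exists and at least $c|E_L|/2$ edges satisfy both $\eta_e\ne\sigma^1_e$ and $p_e\ge\delta$.

Fix an integer $K>M/(2\delta)$. Choose $e_1,\dots,e_K$ independently and uniformly in $E_L$, and let $h$ be the restriction of $g$ to these edges. With probability at least $(c/2)(c\delta/2)^K-o(1)$, the edges are distinct and good, and $\eta\ne\sigma^1$ on all of them.

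For each $j$, first resample $e_j$, which preserves the law of the system. Then apply Lemma 2 to the resampling of the other $K-1$ edges. With probability $1-o(1)$ we get
$$\partial_{e_j}F^1(h)=\partial_{e_j}F^1(g_{e_j}\mathbf 1_{e_j})\qquad\text{for all }j .$$
For large $L$, all these events occur together with positive probability. Then, by convexity,
$$-h\cdot\sigma^1-M=h\cdot\eta-M\le F^1(h)\le h\cdot\nabla F^1(h)=h\cdot\sigma^1 .$$
This is impossible, because $h\cdot\sigma^1\le-K\delta<-M/2$. ∎

Thus $\sigma=\sigma^*(J)$ is a covariant function of $J$. Let $\mu_J$ be uniform on the corresponding pair. This gives (b).

### Proof of (d) for $\beta=\infty$

Fix $\varepsilon>0$ and $K<\infty$. Choose a covariant field $\varphi_e(J)\in[-1,1]$ with $\mathbb E|\varphi_e-\sigma^*_e|<\varepsilon$, where each $\varphi_e$ is a smooth function of finitely many couplings with bounded derivatives. Put
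$$h=-\frac KL\,\varphi(J)\,\mathbf 1_{E_L}.$$

Fix the couplings outside $E_L$. The Jacobian matrix $Dh$ has operator norm $O(1/L)$, so $J\mapsto J+h$ is a diffeomorphism of $\mathbb R^{E_L}$ for large $L$. The relative entropy of the law of $J+h$ with respect to that of $J$ is
$$\mathbb E\big[J\cdot h+\tfrac12|h|^2-\log\det(I+Dh)\big].$$
Gaussian integration by parts gives $\mathbb E[J\cdot h]=\mathbb E\operatorname{tr}Dh$. Also $\log\det(I+Dh)=\operatorname{tr}Dh+O(1)$ and $|h|^2=O(1)$. So the entropy is bounded in $L$. Consequently, events whose probability tends to one for $J$ also have probability tending to one for $J+h$.

Let $\tau=\sigma^*(J+h)$. By the ergodic theorem and the smoothness of $\varphi$, with probability tending to one,
$$\langle|\varphi(J)-\sigma^*(J)|\rangle_{E_L}\le\varepsilon,\qquad\langle|\varphi(J)-\tau|\rangle_{E_L}\le2\varepsilon .$$

Let $\sigma$ be any configuration that is optimal in $\Lambda_L$ for $J$. Compare each of $\sigma,\tau$ with the configuration obtained by substituting the other inside $\Lambda_L$. Adding the two optimality inequalities gives
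$$h\cdot\tau\ge h\cdot\sigma-4\sum_{e\in\partial\Lambda_L}|J_e| .$$
So, with probability tending to one, $\langle\varphi\sigma\rangle_{E_L}\ge\langle\varphi\tau\rangle_{E_L}-C/K$ for an absolute constant $C$. It follows that
$$\langle\sigma^*(J)\,\sigma\rangle_{E_L}\ge1-3\varepsilon-C/K$$
simultaneously for all such $\sigma$.

Let $N_L$ be the largest number of edges of $E_L$ on which such a $\sigma$ differs from $\sigma^*$. Since $\varepsilon$ and $K$ were arbitrary, $\mathbb EN_L=o(L^2)$. A configuration that is optimal in a box is optimal in every sub-box. Tiling by translates of $\Lambda_r$ and using the ergodic theorem gives, a.s.,
$$\limsup_L\frac{N_L}{|\Lambda_L|}\le\frac{\mathbb EN_r}{|\Lambda_r|}+O(1/r).$$
Let $r\to\infty$. For even $A$, the variable $\sigma_A$ is a finite product of edge variables, so (d) follows. ∎

## 5. Proof of (a) and (c)

Let $\beta\in(0,\infty]$. Take any invariant EA$_\beta$ distribution, with conditional laws $\nu_J$. For even $A$, the mean of $|\nu_J(\sigma_{A+v})-\mu_J(\sigma_{A+v})|$ does not depend on $v$. By (d) it is zero. Thus
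$$\nu_J(\sigma_A)=\mu_J(\sigma_A)\quad\text{a.s., for every even }A.\tag{12}$$

By Propositions 6 and 11, every subsequential limit in law of the torus measure, taken jointly with $J$, is a flip-invariant covariant function of $J$. By (12) it equals $\mu_J$. Joint convergence in law with $J$ to a function of $J$ implies convergence in probability. This proves (c).

In particular, $\mu_J$ inherits gauge covariance from the torus: $\mu_{J^{\partial U}}$ is the image of $\mu_J$ under flipping $U$.

It remains to treat odd $A$. Let $f$ be a bounded function of finitely many couplings, let $f_v$ be its translates, and put $Z_v=f_v(J)\,\sigma_{A+v}$. By (12), under our invariant distribution,
$$\mathbb E[Z_0Z_v]=\mathbb E\big[f_0\,f_v\,\mu_J(\sigma_A\sigma_{A+v})\big].$$
For large $|v|$, choose a box $U\supset A$, disjoint from $A+v$, such that neither $f_0$ nor $f_v$ depends on the couplings in $\partial U$. The measure-preserving map $J\mapsto J^{\partial U}$ reverses the sign of the integrand on the right. Hence $\mathbb E[Z_0Z_v]=0$.

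The spatial averages of the stationary field $Z$ therefore tend to zero in $L^2$, so $\mathbb EZ_0=0$. As $f$ is arbitrary, $\nu_J(\sigma_A)=0=\mu_J(\sigma_A)$ a.s. Together with (12), this gives $\nu_J=\mu_J$ and proves (a). ∎
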